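\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[The non cut-off Boltzmann equation with unbounded data]
{Global Solutions of the Boltzmann Equation without Angular Cut-off
for Unbounded Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boltzmann equation, long-range interaction, non cut-off, unbounded
data, compensated integrability, De Giorgi iteration}

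\begin{abstract}
This work proves the global stability of the Maxwellian equilibrium on
$\T^3\times\R^3$ under perturbations which are small only in $L^p_{x,v}$ with
$p$ finite, for all of the inverse-power collision kernels without angular
cut-off. When $\gamma\ge0$ every $p>3$ is allowed, which is the whole range
above the scaling exponent. When $\gamma<0$ we need $p>9/(3+\gamma)$. The
initial mass density may be unbounded and may vanish on open sets. The
solutions are smooth after a short initial layer, smooth at all positive times
if the data are bounded below on a ball of velocities, and converge rapidly to
equilibrium. For data of any size we obtain local existence and a continuation
criterion in weighted $L^p_{x,v}$. The proofs combine a new coercive
inequality, which requires no macroscopic bound, with Serre's compensated
integrability applied to $F^p$.
\end{abstract}

\maketitle
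\tableofcontents

\section{Introduction, main theorems, and historical remarks}

Near equilibrium, the global theory of the Boltzmann equation begins with the
smooth solutions of Ukai \cite{Ukai} from 1974. Far from equilibrium it begins
with the renormalized solutions of DiPerna-Lions \cite{DL} from 1989. Both
works use an angular cut-off. For long-range interactions, renormalized
solutions were found by Alexandre-Villani \cite{AV} in 2002, and the stability
of the Maxwellian was proved around 2010 by Gressman-Strain \cite{GS} and by
Alexandre-Morimoto-Ukai-Xu-Yang \cite{AMUXY}.

The regularity required in the stability theorem has since been lowered many
times. In every version known to us, however, the perturbation is small in a
norm which contains, or controls, a supremum over the position variable. This
is natural, because the collision operator is a diffusion in velocity whose
coefficients are velocity averages of the unknown. In this paper we show that
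the supremum is not needed. The coefficients may initially be both unbounded
and degenerate.

We study the {\em Boltzmann equation}
\begin{equation}\label{boltz}
\partial_tF+v\cdot\nabla_xF=\Q(F,F),\qquad F(0,x,v)=F_0(x,v)\ge0,
\end{equation}
with $x\in\T^3=\R^3/\mathbb{Z}^3$ and $v\in\R^3$. The collision operator is
\[
\Q(G,F)(v)\eqdef\int_{\R^3}dv_*\int_{\sph}d\sigma~B(v-v_*,\sigma)
\,[G_*'F'-G_*F],
\]
where primes and stars indicate evaluation at $v_*$ or at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
The angle between $\sigma$ and $v-v_*$ is denoted by $\theta$.

\subsection*{The Collision Kernel}
As in \cite{GS}, we take $B=|v-v_*|^\gamma b(\cos\theta)$, supported in
$0<\theta\le\pi/2$, where it satisfies
\begin{equation}\label{kernel}
c_b\,\theta^{-1-2s}\le\sin\theta~b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},
\qquad s\in(0,1),\quad\gamma>-3 .
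\end{equation}
All of our {\em a priori} estimates hold under \eqref{kernel} alone. The
existence theorems also use several results from the literature, and for these
we assume
\begin{equation}\label{range}
-1<\gamma+2s<1 .
\end{equation}
The potential $r^{-\alpha}$, $\alpha>1$, has $s=1/\alpha$ and
$\gamma=1-4/\alpha$. Thus \eqref{range} contains every inverse-power law. We
write $\gamma_\pm=\max\{\pm\gamma,0\}$, and we fix throughout an exponent $p$
with
\begin{equation}\label{pgamma}
p_\gamma<p<\infty,\qquad p_\gamma\eqdef\frac{9}{3-\gamma_-}.
\end{equation}
In particular $p_\gamma=3$ when $\gamma\ge0$.

The equilibrium is $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and the corresponding
normalization is
\begin{equation}\label{conservation}
\int_{\T^3\times\R^3}dx\,dv~(1,v,|v|^2)\,(F_0-\mu)=0 .
\end{equation}
The spaces $L^p_k$ and $H^m_k$ carry the weight $\ang v^k=(1+|v|^2)^{k/2}$.
They are defined in Section \ref{sec:spaces}, along with the terms weak,
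regular and admissible. Our first main result is the following.

\begin{theorem}\label{mainGLOBAL}
(Global existence) Suppose \eqref{kernel}, \eqref{range} and \eqref{pgamma}.
Fix $\tau>0$ and positive numbers $A_k$, $k\in\mathbb N$. There is an $\eta>0$
such that if $F_0\ge0$ satisfies \eqref{conservation} and
\begin{equation}\label{data}
\|F_0\|_{L^p_k}\le A_k\quad(k\in\mathbb N),\qquad\|F_0-\mu\|_{L^1}\le\eta,
\end{equation}
then \eqref{boltz} has a global weak solution $F\ge0$ which belongs to
$L^\infty([0,\infty);L^p_k)$ for every $k$. It is a $C^\infty$ classical
solution for $t\ge\tau$. For some $\lambda>0$, all $m,k,N$, and all $t\ge\tau$,
\begin{equation}\label{decay}
\|F(t)-\mu\|_{H^m_k}\lesssim
\begin{cases}e^{-\lambda t},&\gamma\ge0,\\(1+t)^{-N},&\gamma<0.\end{cases}
\end{equation}
If $F_0\ge c$ on $\T^3\times\ball$ for some $c>0$ and some ball
$\ball\subset\R^3$, however small, then $F$ is $C^\infty$ for all $t>0$. If
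$F_0$ is admissible, then $F$ is a regular solution on $[0,\infty)$.
\end{theorem}

In the notation $F_0=\mu+\sqrt\mu f_0$ of \cite{GS}, the hypothesis
\eqref{data} holds as soon as
\[
\|f_0\|_{L^p(\T^3\times\R^3)}\le\eta_0
\]
for a small $\eta_0$. This replaces the smallness of two derivatives, or four
for the soft potentials, in \cite[Theorems 1.1 and 1.2]{GS}. For example, take
$F_0=\rho_0(x)\mu(v)$, where $\rho_0\ge0$ has mean one and $\rho_0-1$ is small
in $L^p(\T^3)$. Then $\rho_0$ may vanish on an open set, and it may have
infinitely many singularities $|x-x_i|^{-a}$ with $a<3/p$. When $\gamma\ge0$ it
suffices that $\rho_0-1$ be small in $H^{1/2+\eps}(\T^3)$, a whole derivative
below the embedding into $L^\infty$. To our knowledge the theorem is new for
smooth data as well, since their amplitude is not restricted.

The second result has no smallness assumption.

\begin{theorem}\label{mainLOCAL}
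(Large data) Suppose \eqref{kernel}, \eqref{range} and \eqref{pgamma}. There
are $k_0$ and $c>0$, depending only on $p$ and $B$, with the following
properties. For every $0\le F_0\in L^p_{k_0}$, equation \eqref{boltz} has a weak
solution with $\|F(t)\|_{L^p_{k_0}}\le2\|F_0\|_{L^p_{k_0}}$ on $[0,T_0)$, where
\begin{equation}\label{lifespan}
T_0=T_0(F_0)\eqdef\min\big\{1,\;c\,\|F_0\|_{L^p_{k_0}}^{-p/(p-3)}\big\}.
\end{equation}
If a maximal regular solution with admissible data has a finite lifespan $T_*$,
then
\begin{equation}\label{rate}
\|F(t)\|_{L^p_{k_0}}\ge\Big(\frac{c}{T_*-t}\Big)^{1-3/p},
\qquad \max\{0,T_*-1\}\le t<T_* .
\end{equation}
\end{theorem}

In the whole space, the symmetry $F\mapsto\lambda F(\lambda t,\lambda x,v)$
multiplies the $L^p_k$ norm by $\lambda^{1-3/p}$. So the exponents in
\eqref{lifespan} and \eqref{rate} are the ones dictated by scaling, and for
$\gamma\ge0$ we cover every finite subcritical $p$.

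\subsection{Function spaces and solutions}\label{sec:spaces}
Following \cite{GS}, single bars denote norms on $\R^3_v$, double bars denote
norms on $\T^3\times\R^3$, and $\ang{\cdot,\cdot}$ is the inner product of
$L^2(\R^3_v)$. We set
\[
|h|_{L^p_k}\eqdef|\ang v^kh|_{L^p},\quad
\|h\|_{L^p_k}\eqdef\|\ang v^kh\|_{L^p},\quad
\|h\|_{H^m_k}\eqdef\sum_{|\alpha|\le m}\|\partial^\alpha_{x,v}h\|_{L^2_k}.
\]
The ball of radius $R$ about the origin is $B_R$.

We call $F_0$ {\em admissible} if it is positive and smooth, and for some $c>0$
each of its derivatives is $O(e^{-c|v|^2})$. A {\em regular solution} on
$[0,T]$ is a continuous function $F\ge0$, bounded in every $L^\infty_q$, which
is a $C^\infty$ solution for $t>0$, and whose derivatives are bounded in every
$L^\infty_q$ on compact subintervals of $(0,T]$. A solution is regular on
$[0,T_*)$ if it is regular on $[0,T]$ for each $T<T_*$.

A {\em weak solution} on $[0,T)$ is a function
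$0\le F\in L^\infty([0,T);L^p_{k_0})$ such that, for every
$\zeta\in C_c^\infty([0,T)\times\T^3\times\R^3)$,
\begin{multline}\label{weak}
\int dt\,dx\,dv~F\,(\partial_t+v\cdot\nabla_x)\zeta+\int dx\,dv~F_0\,\zeta(0)\\
+\int dt\,dx\,dv\,dv_*~FF_*\,\mathcal K\zeta=0 .
\end{multline}
Here $\mathcal K\zeta=\mathrm{p.v.}\int d\sigma\,B(\zeta'-\zeta)$. Taylor's
formula gives
$|\mathcal K\zeta|\lesssim|\zeta|_{C^2}|v-v_*|^\gamma\ang{v-v_*}^2$.

\subsection{Historical discussion}
After \cite{GS,AMUXY}, the spatial regularity in the stability theorem was
lowered to $B^{3/2}_{2,1}$ by Morimoto-Sakamoto \cite{MS} in 2016, and to the
Wiener algebra by Duan-Liu-Sakamoto-Strain \cite{DLSS} in 2021. Polynomial
velocity tails were treated, among others, by Alonso-Morimoto-Sun-Yang
\cite{AMSY1} and Cao-He-Ji \cite{CHJ}. Perturbations which are small in weighted
$L^\infty_{x,v}$ were handled in \cite{AMSY2}, by Silvestre-Snelson \cite{SS},
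and by Henderson-Snelson-Tarfulea \cite{HST2}. More recently, for
$\gamma+2s\le0$ in the whole space, Chen-Nguyen-Yang \cite{CNY} allowed velocity
singularities of critical strength, in a norm which contains a supremum in $x$.
These are the closest predecessors of Theorem \ref{mainGLOBAL}. In each of them
the initial mass density is uniformly close to a constant.

For large data, classical solutions exist locally in weighted $L^\infty_{x,v}$
when $\gamma<0$ \cite{HST2}, and there is a local theory in weighted
$H^3_xL^2_v$ when $\gamma\ge0$ \cite{LLX}. The conditional regularity theorem of
Imbert-Silvestre \cite{IS} and the continuation criteria in
\cite{HST1,HST3,GHS} all assume bounds which are uniform in $x$. The criterion
\eqref{rate} does not, although it uses a higher velocity weight. The obstacle
to a finite exponent is described in the introduction of \cite{HST2}: the
derivative of $\int F^p$ contains $p+1$ factors of $F$ at the same point $x$.

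With an angular cut-off more is known. Duan-Huang-Wang-Yang \cite{DHWY} treated
bounded data of large amplitude, Ars\'enio \cite{Ars} constructed solutions near
vacuum in $L^3_{x,v}$ by dispersive estimates, and Qi \cite{Qi} has recently
studied singular data for hard spheres. With a cut-off the gain and loss terms
make sense separately, and the equation can be integrated along free transport.
This is not possible under \eqref{kernel}.

\subsection{Limitations, and possibilities for the future}
We do not prove uniqueness for rough data; see \cite{HST2,DS} for uniqueness
theorems in other classes. We also leave open the endpoint $p=3$, the best
exponent when $\gamma<0$, and smoothness on $(0,\tau)$ for data without a lower
bound. Theorem \ref{mainGLOBAL} weakens the hypothesis on the data in \cite{GS},
but it does not contain every assertion of that paper. We work in three
dimensions under \eqref{range}, we obtain only rapid polynomial decay when
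$-2s\le\gamma<0$, and we need $L^p$ rather than $L^2$ integrability in $v$.
Finally, when $\gamma>0$ the existence theorems use the local theory of the
preprint \cite{LLX}; see (K1) in Section \ref{sec:known}. The estimates of
Section \ref{sec:mainest} are independent of it.

\section{Notation, basic identities, the main estimates, and our strategy}

We write $A\lesssim A'$ if $A\le CA'$ for a constant $C$ which may always depend
on $p$ and $B$. We abbreviate
\[
\Tr\eqdef\partial_t+v\cdot\nabla_x,\qquad\vartheta\eqdef\frac3p\in(0,1),
\]
and $p'$ is the exponent dual to $p$. The symbols $\iint$ and $\iiint$ denote
integration in $dv\,dv_*$ and $dv\,dv_*\,d\sigma$. Manipulations of singular
integrals are performed with $b\ind_{\theta>\eps}$ in place of $b$, after which
$\eps\to0$. The dissipation is
\[
D_F(g)\eqdef\iiint BF_*(g'-g)^2 .
\]

\subsection{Basic identities}
The pre-post collisional change of variables gives
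\begin{equation}\label{prepost}
\ang{\Q(F,u),\zeta}=\iiint BF_*u\,(\zeta'-\zeta).
\end{equation}
We have $|v'-v_*|=|v-v_*|\cos\frac\theta2$ and $|v'-v|=|v-v_*|\sin\frac\theta2$.
Polar coordinates about $v_*$, respectively $v$, then give the familiar formulas
(see \cite{ADVW})
\begin{align}
\int dv\,d\sigma~\chi(\theta)|v-v_*|^a\Phi(v')
&=\int dv\,d\sigma~\frac{\chi(\theta)}{\cos^{3+a}\frac\theta2}|v-v_*|^a\Phi(v),
\label{regular}\\
\int dv_*d\sigma~\chi(\theta)|v-v_*|^a\Phi(v')
&=\int dv_*d\sigma~\frac{\chi(\theta)}{\sin^{3+a}\frac\theta2}|v-v_*|^a\Phi(v_*),
\label{singular}
\end{align}
for $\chi,\Phi\ge0$ and $a\in\R$. The first one yields the cancellation lemma of
\cite{ADVW},
\begin{equation}\label{cancel}
\int dv\,d\sigma~B(\Phi'-\Phi)=C_B\int dv~|v-v_*|^\gamma\Phi,
\qquad 0<C_B<\infty .
\end{equation}
If $\varphi$ is the azimuth of $\sigma$ about $v-v_*$, measured from a suitable
origin, then
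\begin{equation}\label{energy}
\ang{v'}^2=\ang v^2\cos^2\tfrac\theta2+\ang{v_*}^2\sin^2\tfrac\theta2
+|v\times v_*|\sin\theta\cos\varphi .
\end{equation}
For $F\ge0$ we will use the following known bound, which is proved in Appendix
\ref{app}:
\begin{equation}\label{pointQ}
|\Q(F,\psi)(v)|\lesssim|\psi|_{C^2}\int dv_*~F_*|v-v_*|^\gamma\ang{v-v_*}^{2s}.
\end{equation}
Lastly, H\"older's inequality shows that
\begin{equation}\label{riesz}
\sup_v\int dv_*~F_*|v-v_*|^{-a}\lesssim|F|_{L^p_3},
\qquad0\le a\le\gamma_-+2\vartheta .
\end{equation}
Indeed, the condition $(\gamma_-+2\vartheta)p'<3$ is the same as $p>p_\gamma$.

\subsection{Main estimates}\label{sec:mainest}
The results in this subsection assume only \eqref{kernel} and \eqref{pgamma}. The
first one concerns functions of $v$ alone. It says that collisions can hardly
increase the $L^p$ norm of a function which is concentrated near a plane.

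\begin{lemma}\label{coercive}
(Main coercive inequality) There is a $k_*$ such that for every $k\ge k_*$,
every Schwartz function $F\ge0$, and every affine function $\ell$ on $\R^3$ with
$|\nabla\ell|=1$,
\[
\ang{\Q(F,F),\ang v^{kp}F^{p-1}}\le
C_k\,|F|_{L^p_{k_*}}\int dv~\ang v^{kp-2}F^p\,|\ell|^{2\vartheta}.
\]
The constant $C_k$ does not depend on $F$ or $\ell$.
\end{lemma}

We fix once and for all $k_0\ge k_*+1$ such that $k_0p$ is an even integer.

\begin{theorem}\label{LpEst}
(Propagation of $L^p$ norms) There is a $c>0$ in \eqref{lifespan} such that
every regular solution on $[0,T]$ satisfies
\begin{equation}\label{double}
\|F(t)\|_{L^p_{k_0}}\le2\|F(0)\|_{L^p_{k_0}},
\qquad 0\le t\le\min\{T,T_0(F(0))\}.
\end{equation}
Moreover, suppose that $T\le1$ and $\|F(t)\|_{L^p_{k_0}}\le A$ on $[0,T]$. If
$k\ge k_0$ and $kp$ is an even integer, then on $[0,T]$
\begin{equation}\label{moments}
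\|F(t)\|_{L^p_k}\le C_{k,A}\big(1+\|F(0)\|_{L^p_k}\big).
\end{equation}
\end{theorem}

The last estimate compares $F$ with a reference profile. Let $\phi(v)\ge0$ be a
Schwartz function with $\phi\ge4c_0>0$ on a ball $\ball$, and put
$\iota\eqdef\frac{2(p-3)}{3(p-1)}$.

\begin{theorem}\label{PointEst}
(Pointwise bounds) Let $F$ be a regular solution on $[0,T]$, $T\le1$, with
$\|F(t)\|_{L^p_k}\le A_k$ for all $t$ and all $k\in\mathbb N$. Let $q\ge6$,
$\kappa>0$ and $0\le\tau<T$. Choose a sign, and set $f=\pm(F-\phi)/\kappa$.
Assume one of the following:
\begin{enumerate}
\item[(i)] $\tau=0$ and $f(0)\le\frac12\ang v^{-q}$;
\item[(ii)] $\tau>0$, the sign is minus, and $\kappa\le c_0$;
\item[(iii)] $\tau>0$ and $F\ge2c_0$ on $[0,T]\times\T^3\times\ball$.
\end{enumerate}
There is an $\eps_*\in(0,1]$, depending only on $(A_k)$, $q$, $\tau$, $\phi$,
$c_0$, $\ball$ and $\min\{\kappa,1\}$, such that
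\begin{equation}\label{small}
\int_0^Tdt~\|F(t)-\phi\|_{L^1}^{\iota}\le\eps_*\kappa^2
\end{equation}
implies $f\le\ang v^{-q}$ on $[\tau,T]\times\T^3\times\R^3$.
\end{theorem}

Notice that \eqref{small} holds if $\kappa$ is large, if $F$ is close to $\phi$
in $L^1$, or, in case (i), if $T$ is small. We will use all three possibilities.

\subsection{Overview of our proof}
For a function $h(v)\ge0$, define a non-negative symmetric $4\times4$ matrix and
a number by
\[
M[h]\eqdef\int dv~h(v)\,(1,v)\otimes(1,v),\qquad
\V[h]\eqdef(\det M[h])^{1/3}.
\]
Serre \cite{Ser1,Ser2} discovered that such a determinant is integrable in
$(t,x)$ whenever the space-time divergence of the matrix is a finite measure. In
kinetic theory he applied this to the mass-momentum tensor $M[F]$; see also
\cite{Wang}. We apply it to $M[h]$ where $h$ is $F^p$ times a weight. Since $\V$
is homogeneous of degree $4/3$, this controls a quantity of degree $4p/3$ in
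$F$. The collision term has degree $p+1$, and $p+1<4p/3$ exactly when $p>3$.

Two difficulties remain. First, $\V[h]$ degenerates when $h$ concentrates near a
plane. Lemma \ref{coercive} shows that the growth of the $L^p$ norm degenerates
at the same rate, because grazing collisions move particles off any plane.
Second, $h$ obeys no conservation law, and Lemma \ref{coercive} is only an upper
bound. But for a non-negative density an upper bound on the source gives an
$L^1$ bound on it, and the momentum of $h$ is a linear combination of
non-negative densities.

Theorem \ref{PointEst} is proved by a De Giorgi iteration in which level sets
are measured against the collision frequency, so that no lower bound on the
diffusion is needed. Case (ii) rests on a dichotomy at each $(t,x)$. Either the
gas is dense enough to diffuse, or $(\phi-F)_+$ is spread out in velocity, and
then the determinant is large.

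Several ingredients are borrowed. The use of convexity and of \eqref{cancel} for
$L^p$ norms follows the space homogeneous theory of Desvillettes-Mouhot
\cite{DM}. The Povzner-type damping of size $k^s$ appears in the $L^2$ estimates
of \cite{AMSY1,CHJ}. Level sets with polynomial weights were used in
\cite{AMSY2}, and \eqref{young} below is a form of Young's inequality for the
gain term, which goes back to Gustafsson \cite{Gus}. The final continuity
argument is modeled on \cite{SS}, with the relative entropy used as in
\cite{DHWY}.

\subsection{Outline of the rest of the article}
Sections \ref{sec:coer}, \ref{sec:spacetime} and \ref{sec:point} prove Lemma
\ref{coercive}, Theorem \ref{LpEst} and Theorem \ref{PointEst}, in that order.
In Section \ref{sec:exist} we state the known results that we need and deduce
the main theorems.

\section{The main coercive inequality}\label{sec:coer}

In this section $F\ge0$ is a Schwartz function of $v$, and
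\[
w\eqdef\ang v^k,\qquad G\eqdef wF,\qquad g\eqdef G^{p/2},\qquad
y\eqdef\ang{v_*}/\ang v .
\]

\subsection{Large velocities}
We first show that only collisions with $\ang v\lesssim\ang{v_*}$ contribute to
the growth of the weighted norm.

\begin{proposition}\label{povzner}
For all sufficiently large $k$ there is a $C_k$ such that
\[
p\ang{\Q(F,F),w^pF^{p-1}}\le-\tfrac12D_F(g)
+\iint|v-v_*|^\gamma F_*g^2\,(C_ky^2-1).
\]
\end{proposition}

\begin{proof}
Put $\mathcal L=\iint|v-v_*|^\gamma F_*g^2$,
$\mathcal A=\{y\sin\frac\theta2\le10\}$ and $\varrho=\ind_{\mathcal A}w'/w$. By
\eqref{prepost}, the left side equals
\[
\iiint BF_*\,p\big(\varrho G(G')^{p-1}-G^p\big)+pJ,\qquad
J\eqdef\iiint\ind_{\mathcal A^c}BF_*Fw'(G')^{p-1}.
\]
From \eqref{energy} we have
$\ang{v'}\le\ang v\cos\frac\theta2+\ang{v_*}\sin\frac\theta2$, which is at most
$\frac{11}{10}\ang{v_*}\sin\frac\theta2$ on $\mathcal A^c$. Hence, using
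\eqref{singular} for the term with $G'$,
\[
J\le\iiint B\,(\tfrac{11}{10}\sin\tfrac\theta2)^kF\,\big(G_*^p+(G')^p\big)
\le\eps_k\mathcal L,\qquad
\eps_k\eqdef2\int d\sigma~b\,
\frac{(\frac{11}{10}\sin\frac\theta2)^k}{\sin^{3+\gamma}\frac\theta2}.
\]
Since $\frac{11}{10}\sin\frac\pi4<1$, we have $\eps_k\to0$ as $k\to\infty$.

For the main term, the arithmetic-geometric mean inequality gives
\[
p\varrho G(G')^{p-1}\le(p-2)(g')^2+2\varrho^{p/2}gg'
=(p-1)(g')^2+\varrho^pg^2-(g'-\varrho^{p/2}g)^2 .
\]
Also $(g'-\varrho^{p/2}g)^2\ge\frac12(g'-g)^2-(\varrho^{p/2}-1)^2g^2$. Therefore
\begin{multline}\label{convex}
p\big(\varrho G(G')^{p-1}-G^p\big)\\
\le(p-1)\big((g')^2-g^2\big)-\tfrac12(g'-g)^2+2(\varrho^p-\varrho^{p/2})g^2 .
\end{multline}
By \eqref{cancel}, the first term contributes $(p-1)C_B\mathcal L$.

For the last term, let $\Psi(z)=2(z^{kp/2}-z^{kp/4})$. This function is $C^2$ on
$[0,\infty)$ when $kp\ge8$, and $\Psi\ge-\frac12$. On $\mathcal A$,
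\eqref{energy} gives
\[
2(\varrho^p-\varrho^{p/2})=\Psi(\cos^2\tfrac\theta2+\xi),\qquad
\xi=y^2\sin^2\tfrac\theta2+\frac{|v\times v_*|}{\ang v^2}\sin\theta\cos\varphi .
\]
Here $|\xi|\le12y\sin\frac\theta2\le120$, and the mean of $\xi$ in $\varphi$ is
$y^2\sin^2\frac\theta2$. The set $\mathcal A$ does not depend on $\varphi$. So on
$\mathcal A$, Taylor's formula shows that
\[
\frac1{2\pi}\int_0^{2\pi}d\varphi~2(\varrho^p-\varrho^{p/2})
\le\Psi(\cos^2\tfrac\theta2)+C_ky^2\theta^2 .
\]
This also holds on $\mathcal A^c$, where the left side is zero and $y\theta\ge20$.
The last term of \eqref{convex} thus contributes at most
\[
-\Lambda_k\mathcal L+C_k\iint|v-v_*|^\gamma F_*g^2y^2,\qquad
\Lambda_k\eqdef-\int d\sigma~b\,\Psi(\cos^2\tfrac\theta2).
\]
Now $-\Psi(\cos^2\frac\theta2)$ is non-negative, and for
$k^{-1/2}\le\theta\le2k^{-1/2}$ it is bounded below uniformly in large $k$. Hence
$\Lambda_k\gtrsim k^s$. The proof is complete once $k$ is so large that
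$\Lambda_k\ge1+(p-1)C_B+p\eps_k$.
\end{proof}

\subsection{Escape from a plane}

\begin{proof}[Proof of Lemma \ref{coercive}]
Choose $k_*\ge7+\gamma_++4/s$ such that Proposition \ref{povzner} holds for all
$k\ge k_*$. Constants in this proof may depend on $k$.

Fix $v\ne v_*$ and $\eps\in(0,1]$. We have
\[
\ell(v')=\ell\Big(\frac{v+v_*}2\Big)+\frac{|v-v_*|}2\,\nabla\ell\cdot\sigma .
\]
So the inequality $|\ell(v')|\le\eps^2|v-v_*|/24$ confines $\nabla\ell\cdot\sigma$
to an interval of length $\eps^2/6$. By Archimedes' theorem it confines $\sigma$
to a set of area at most $\pi\eps^2/3$. The cap $\{\theta\le\eps\}$ has area at
least $2\pi\eps^2/3$. Hence the cap has a subset of area at least $\pi\eps^2/3$
on which
\[
1\lesssim\eps^{-4}|v-v_*|^{-2\vartheta}|\ell(v')|^{2\vartheta}
\qquad\text{and}\qquad1\lesssim\eps^{2+2s}b(\cos\theta).
\]
Averaging $g^2\le2(g'-g)^2+2(g')^2$ over this subset, we obtain
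\begin{equation}\label{escape}
g^2\lesssim\eps^{2s}\int d\sigma~b\,(g'-g)^2
+\frac{\eps^{-6}}{|v-v_*|^{2\vartheta}}
\int_{\theta\le\eps}d\sigma~(g')^2|\ell(v')|^{2\vartheta}.
\end{equation}

Let $\mathcal G=\{(v,v_*):C_ky^2\ge1\}$. Since $y\le\ang{v_*}$, the last term in
Proposition \ref{povzner} is at most
\[
C_k\iint\ind_{\mathcal G}|v-v_*|^\gamma\ang{v_*}^2F_*g^2 .
\]
Insert \eqref{escape} with $\eps=\eps_0\ang{v_*}^{-1/s}$. If $\eps_0=\eps_0(k)$ is
small, then the first term of \eqref{escape} contributes at most
$\frac12D_F(g)$. For the second term, put $h=\ang v^{-2}g^2$. On $\mathcal G$ we
have $\ang{v'}+|v-v_*|\lesssim\ang{v_*}$, so that
\[
|v-v_*|^\gamma(g')^2\lesssim\ang{v_*}^{2+\gamma_+}|v-v_*|^{-\gamma_-}h' .
\]
We now drop $\ind_{\mathcal G}$ and apply \eqref{regular}, which is allowed because
$\eps$ depends only on $v_*$. As the cap has area $O(\eps^2)$, the second term
contributes at most a constant times
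\[
\iint\ang{v_*}^{4+\gamma_++4/s}F_*\,|v-v_*|^{-\gamma_--2\vartheta}
\,h\,|\ell|^{2\vartheta}.
\]
By \eqref{riesz}, the integral in $v_*$ is $\lesssim|F|_{L^p_{k_*}}$.
\end{proof}

\section{Space-time estimates and compensated integrability}\label{sec:spacetime}

\subsection{The determinant}
The functional $\V$ is homogeneous of degree $4/3$. It is also monotone, since
$h_1\le h_2$ implies $M[h_1]\le M[h_2]$.

\begin{lemma}\label{det}
Let $0\le h\in L^1_2(\R^3)$. There is an affine $\ell$ with $|\nabla\ell|=1$ such
that
\begin{equation}\label{det1}
\Big(\int dv~h\Big)^{1/3}\int dv~h\,\ell^2\le\V[h].
\end{equation}
Furthermore, for every $\alpha>0$,
\begin{equation}\label{det2}
\alpha^{4/3}\,|\{h>\alpha\}|^2\lesssim\V[h].
\end{equation}
\end{lemma}

\begin{proof}
Let $m=\int h>0$, $u=m^{-1}\int vh$ and $\Sigma=\int h\,(v-u)\otimes(v-u)$. Then
$\det M[h]=m\det\Sigma$. For \eqref{det1}, take $\ell=\omega\cdot(v-u)$, where
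$\omega$ is a unit eigenvector for the least eigenvalue of $\Sigma$.

For \eqref{det2} it suffices to consider $h=\ind_E$ and to show
$\det M[h]\gtrsim|E|^6$. Volume preserving affine maps change neither side, so we
may assume that $u=0$ and that $\Sigma$ is a multiple of the identity. Then
$\det\Sigma=(\frac13\int_E|v|^2)^3\gtrsim|E|^5$.
\end{proof}

We use Serre's inequality \cite{Ser1,Ser2} in the following form. Let $\mathsf A$
be a compactly supported, integrable field of non-negative symmetric $4\times4$
matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
\[
\Big(\int_{\R^4}(\det\mathsf A)^{1/3}\Big)^{3/4}
\le C\,|\operatorname{Div}\mathsf A|(\R^4).
\]

\begin{lemma}\label{CI}
Let $I=[t_1,t_2]$ have length at most one. Let $h(t,x,v)\ge0$ be $C^1$ in
$(t,x)$, with $h$ and $\nabla_{t,x}h$ rapidly decaying in $v$. Then
\begin{equation}\label{serre}
\Big(\int_{I\times\T^3}\V[h]\Big)^{3/4}\lesssim\sup_I\|h\|_{L^1_2}
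+\int_{I\times\T^3}\Big|\int dv~(1,v)\,\Tr h\Big| .
\end{equation}
If $\int dv\,\Tr h\le\mathcal R(t,x)$ for some $\mathcal R\ge0$, then
\begin{equation}\label{oneside}
\int_{I\times\T^3}\Big|\int dv~\Tr h\Big|
\le\|h(t_1)\|_{L^1}+2\int_{I\times\T^3}\mathcal R .
\end{equation}
\end{lemma}

\begin{proof}
Extend $h$ periodically, and take $0\le\chi\in C_c^\infty(\R^3)$ with $\chi=1$ on
$[0,1]^3$. Apply Serre's inequality to $\mathsf A=\ind_I(t)\chi(x)M[h]$. We have
$\operatorname{Div}M[h]=\int dv\,(1,v)\Tr h$, and the terms in which a derivative
falls on $\ind_I\chi$ have mass $\lesssim\sup_I\|h\|_{L^1_2}$. This proves
\eqref{serre}. For \eqref{oneside}, the function $S=\int dv\,\Tr h$ satisfies
$|S|\le2\mathcal R-S$ and $\int_{I\times\T^3}S\ge-\|h(t_1)\|_{L^1}$.
\end{proof}

For regular solutions we apply this lemma with $t_1>0$. The resulting estimates
extend to $t_1=0$ by continuity.

\subsection{Propagation of $L^p$ norms}

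\begin{proof}[Proof of Theorem \ref{LpEst}]
Fix $k\ge k_0$ with $kp$ even, and let $\delta\in[0,1]$. Constants may depend on
$k$ but not on $\delta$. Define
\[
H=\ang v^{k_0p-2}+\delta\ang v^{kp-2},\qquad h=HF^p,\qquad m(t,x)=\int dv~h,
\]
and
\[
E(t)=\|h(t)\|_{L^1_2}=\|F(t)\|_{L^p_{k_0}}^p+\delta\|F(t)\|_{L^p_k}^p .
\]
Let $\mathcal W$ be the finite family of non-negative weights
\[
\ang v^{k_0p-2},\quad\ang{v-je_i}^{k_0p},\quad
\delta\ang v^{kp-2},\quad\delta\ang{v-je_i}^{kp},
\]
where $e_1,e_2,e_3$ is the standard basis and $j=0,1,\dots,kp$. The function
$z\mapsto\ang{v-ze_i}^{kp}$ is a polynomial of degree $kp$, and its derivative at
$z=0$ is $-kp\,v_i\ang v^{kp-2}$. The same is true with $k_0$ in place of $k$. By
Lagrange interpolation, $H$ and $v_iH$ are therefore linear combinations of the
elements of $\mathcal W$, with coefficients independent of $\delta$.

At each $(t,x)$, choose $\ell$ as in \eqref{det1}. The operator $\Q$ commutes with
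translations in $v$, so Lemma \ref{coercive} applies to every $W\in\mathcal W$.
Since $|F|_{L^p_{k_*}}\le m^{1/p}=m^{\vartheta/3}$, it gives
\begin{align*}
\int dv~\Tr(WF^p)&=p\ang{\Q(F,F),WF^{p-1}}
\le Cm^{\vartheta/3}\int dv~h|\ell|^{2\vartheta}\\
&\le Cm^{1-\vartheta}\Big(m^{1/3}\int dv~h\ell^2\Big)^\vartheta
\le Cm^{1-\vartheta}\V[h]^\vartheta .
\end{align*}
For $0\le t-t_1\le1$, put
$R(t)=\int_{[t_1,t]\times\T^3}m^{1-\vartheta}\V[h]^\vartheta$. Integration of the
last inequality shows that $E(t)\le E(t_1)+CR(t)$. Next, apply \eqref{oneside} to
each $WF^p$, take linear combinations, and use \eqref{serre}. The result is
\[
\Big(\int_{[t_1,t]\times\T^3}\V[h]\Big)^{3/4}\lesssim E(t_1)+R(t).
\]
Since $\int dx\,m\le E$, H\"older's inequality now yields
\[
R(t)\lesssim(t-t_1)^{1-\vartheta}\big(E(t_1)+R(t)\big)^{1-\vartheta+4\vartheta/3}
=(t-t_1)^{1-3/p}\big(E(t_1)+R(t)\big)^{1+1/p}.
\]
The function $R$ is continuous and $R(t_1)=0$. Hence there is a $c_k>0$ such that
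\begin{equation}\label{step}
E(t)\le2E(t_1),\qquad\int_{[t_1,t]\times\T^3}\V[h]\lesssim E(t_1)^{4/3},
\end{equation}
as long as $t-t_1\le\min\{1,c_kE(t_1)^{-1/(p-3)}\}$. The choice $k=k_0$,
$\delta=0$ proves \eqref{double}.

For \eqref{moments}, take $\delta=A^p/(A^p+\|F(t_1)\|^p_{L^p_k})$. Then
$E(t_1)\le2A^p$, so \eqref{step} holds on an interval whose length depends only on
$k$ and $A$. On that interval
\[
\|F(t)\|_{L^p_k}^p\le4A^p/\delta=4\big(A^p+\|F(t_1)\|_{L^p_k}^p\big).
\]
A bounded number of such intervals covers $[0,T]$.
\end{proof}

Since $F^p\le h$, the same covering shows that under the hypotheses of
\eqref{moments}
\begin{equation}\label{VF}
\int_{[0,T]\times\T^3}\V[F^p]\le C_A .
\end{equation}

\section{Pointwise estimates with degenerate, unbounded coefficients}
\label{sec:point}

This section proves Theorem \ref{PointEst}. We assume its hypotheses, including
\eqref{small} with an $\eps_*\le1$ to be chosen. Constants may depend on the
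quantities listed in the theorem, but not on $\eps_*$ or $T$. Define
\[
\nu(t,x,v)\eqdef\ang v^5\int dv_*~|v-v_*|^\gamma\ang{v_*}^2F_*,\qquad
\Omega_t\eqdef[t,T]\times\T^3 .
\]
We begin by observing that, for every $J\ge0$,
\begin{equation}\label{tails}
\int_{\Omega_0}\int dv~\ang v^Jf^2
\Big(1+\int dv_*~|v-v_*|^\gamma\ang{v_*}^JF_*\Big)\le C_J\,\eps_* .
\end{equation}
Indeed, by \eqref{riesz} and H\"older's inequality, the velocity integral is
$\lesssim(1+|F|_{L^p_k})|f|^2_{L^3_k}$ for some $k=k(J)$. Its integral in $x$ is
then $\lesssim\|f\|_{L^3_k}^2$. Interpolation between $L^1$ and a weighted $L^p$
space bounds this by $C\kappa^{-2}\|F-\phi\|_{L^1}^\iota$, and \eqref{small}
applies.

\subsection{The energy of a truncation}
For $\lambda\in[\frac12,1]$ let $u=f-\lambda\ang v^{-q}$ and $g=u_+$. The function
$g$ has compact support in $v$. Set
\[
X(g;t_1)\eqdef\sup_{[t_1,T]}\|g\|_{L^2_1}^2+\int_{\Omega_{t_1}}D_F(g)
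+\Big(\int_{\Omega_{t_1}}\V[g^2]\Big)^{3/4}.
\]

\begin{proposition}\label{truncation}
For $0\le t_1<T$ we have
\[
X(g;t_1)\lesssim\|g(t_1)\|_{L^2_1}^2+\int_{\Omega_{t_1}}\int dv~\nu\,(g^2+g).
\]
\end{proposition}

\begin{proof}
We have $\Tr u=\Q(F,u)+\Q(F,\psi)$, where
$\psi=\pm\phi/\kappa+\lambda\ang v^{-q}$ is bounded in $C^2$. Let $W\ge1$ be one of
the weights $1$, $\ang v^2$, $\ang{v-e_i}^2$. Since $u\le g$ and $ug=g^2$, formula
\eqref{prepost} gives
\begin{multline*}
2\ang{\Q(F,u),Wg}\le\iiint BF_*\,(2gg'W'-2g^2W)\\
=\iiint BF_*\big\{-(g'-g)^2W'+\big((g')^2W'-g^2W\big)+g^2(W'-W)\big\}.
\end{multline*}
We use \eqref{cancel} on the second term. For the third, \eqref{energy} and a
translation give $\int d\sigma\,b\,(W'-W)\le C\ang{v_*}^2$. Finally
$W|\Q(F,\psi)|\lesssim\nu$ by \eqref{pointQ}. Altogether,
\[
\int dv~\Tr(Wg^2)\le-D_F(g)+C\int dv~\nu\,(g^2+g).
\]
The choice $W=\ang v^2$ controls the first two terms of $X$. The functions $1$ and
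$v_i$ are linear combinations of our weights, so Lemma \ref{CI} controls the third.
\end{proof}

\subsection{The size of a level set}
The next estimate replaces the Sobolev inequality in the iteration. Put
\[
\beta_0\eqdef\frac12\Big(\frac1{p_\gamma}-\frac1p\Big)\in\Big(0,\frac16\Big),
\qquad\beta\eqdef\frac{s\beta_0}3 .
\]

\begin{proposition}\label{level}
Let $R\ge1$, $\alpha>0$ and $z=X(g;t_1)/\alpha^2$. Then
\[
\int_{\Omega_{t_1}}\iint_{B_R\times B_R}|v-v_*|^\gamma F_*\ind_{g>\alpha}
\lesssim R^{2+\gamma_+}\big(z^{1+\beta}+z^{1+\beta_0}\big).
\]
\end{proposition}

\begin{proof}
At a fixed $(t,x)$, let $E=\{v:g>\alpha/2\}$. Then
\begin{equation}\label{alternative}
\ind_{g>\alpha}\le4\alpha^{-2}(g'-g)^2+\ind_E(v)\ind_E(v').
\end{equation}
Average this over the ring $S=\{\sigma:\eps/2\le\theta\le\eps\}$, where
$0<\eps\le1$. After integration in $v$ and $v_*$, the first term contributes
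$\lesssim\eps^{2s}\alpha^{-2}D_F(g)$.

For the second term, let $r=2p_\gamma/3\ge2$. Then $\gamma_-/3=1-2/r$, and in
particular $\gamma_-r'<3$. H\"older's inequality and \eqref{singular} give
\begin{equation}\label{young}
\begin{split}
\eps^{-2}\iiint&\ind_S\ind_{B_R}(v_*)|v-v_*|^{-\gamma_-}F_*\ind_E(v)\ind_E(v')\\
&\lesssim|F|_{L^r(B_R)}|E|^{1/r}
\Big(\eps^{-3}\iint_{E\times E}|v-v_*|^{-\gamma_-r'}\Big)^{1/r'}\\
&\lesssim\eps^{-3}|F|_{L^r(B_R)}|E|^{1/r+2/r'-\gamma_-/3}
=\eps^{-3}|F|_{L^r(B_R)}|E|^{1+1/r}.
\end{split}
\end{equation}
By \eqref{det2}, the weak $L^{2p/3}$ norm of $F(t,x,\cdot)$ is
$\lesssim\V[F^p]^{\vartheta/4}$. Since $2\le r<2p/3$, it follows that
\[
|F|_{L^r(B_R)}\lesssim R^2\,\V[F^p]^{\vartheta/4}.
\]

Now we integrate in $(t,x)$. Chebyshev's inequality gives
$\int_{\Omega_{t_1}}|E|\lesssim z$, and \eqref{det2} gives
$\int_{\Omega_{t_1}}|E|^2\lesssim z^{4/3}$. Hence
$\int_{\Omega_{t_1}}|E|^d\lesssim z^{(d+2)/3}$ for $1\le d\le2$. The number
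$d=(1+\frac1r)/(1-\frac\vartheta4)$ lies in this range. By H\"older's inequality
and \eqref{VF},
\[
\int_{\Omega_{t_1}}\V[F^p]^{\vartheta/4}|E|^{1+1/r}
\lesssim z^{(1-\vartheta/4)(d+2)/3}
=z^{1+\frac1{3r}-\frac\vartheta6}=z^{1+\beta_0}.
\]
The integral in the proposition is therefore
$\lesssim\eps^{2s}z+R^{2+\gamma_+}\eps^{-3}z^{1+\beta_0}$. We finish by choosing
$\eps=\min\{1,z^{\beta_0/6}\}$.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{PointEst}]
For $j\ge0$ set
\[
g_j=\big(f-(1-2^{-j-1})\ang v^{-q}\big)_+,\qquad t_j=(1-2^{-j})\tau,\qquad
\tilde f=\ang v^qf,
\]
and
\[
X_j=X(g_j;t_{j+1}),\quad
Y_j=\int_{\Omega_{t_j}}\int dv~\nu\tilde f^2\ind_{g_j>0},\quad
Z_j=\int_{\Omega_{t_j}}|g_j|_{L^2_1}^2 .
\]
In case (i) we put $Z_j=0$ instead. Where $g_j>0$ we have $\tilde f>\frac12$ and
$g_j\le\tilde f$, so that $g_j^2+g_j\le3\tilde f^2$. In case (i), $g_j(0)=0$. In
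the other cases there is a time in $[t_j,t_{j+1}]$ at which
$\|g_j\|^2_{L^2_1}\le2^{j+1}Z_j/\tau$. So Proposition \ref{truncation} gives
\begin{equation}\label{XYZ}
X_j\lesssim Y_j+2^jZ_j .
\end{equation}
In particular $X_0\lesssim\eps_*$, by \eqref{tails}. We suppose that $0<X_j\le1$
and estimate $X_{j+1}$.

We start with $Y_{j+1}$. Write out the integral which defines $\nu$, and let
$R\ge1$. By \eqref{tails}, the region $\max\{|v|,|v_*|\}\ge R$ contributes at most
$C_JR^{-J}$ for any $J$. Where $g_{j+1}>0$ we have $\ang v^qg_j>2^{-j-2}$, and hence
$\tilde f\le2^{j+3}\ang v^qg_j$. With $\alpha_j=2^{-j-2}(2R)^{-q}$, the remaining
region therefore contributes at most a constant times
\[
4^jR^{7+2q}\int_{\Omega_{t_{j+1}}}\iint_{B_R\times B_R}
|v-v_*|^\gamma F_*\,g_j^2\ind_{g_j>\alpha_j}.
\]
We bound $g_j^2\ind_{g_j>\alpha_j}$ by the sum of $4\alpha^2\ind_{g_j>\alpha}$ over
$\alpha=2^i\alpha_j$, $i\ge0$, and apply Proposition \ref{level} to each term. The
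series are geometric, and $0<2\beta<2\beta_0<1$. So the last integral is
$\lesssim R^{2+\gamma_+}\alpha_j^{-1}X_j^{1+\beta}$. With $a=9+3q+\gamma_+$ we have
shown that
\[
Y_{j+1}\lesssim8^jR^aX_j^{1+\beta}+C_JR^{-J}.
\]
The choices $R=X_j^{-\beta/(2a)}$ and $J=4a/\beta$ yield
\begin{equation}\label{Yest}
Y_{j+1}\lesssim8^jX_j^{1+\beta/2}.
\end{equation}

We turn to $Z_{j+1}$ in cases (ii) and (iii). Call $(t,x)$ {\em dilute} if
$F(t,x,\cdot)<2c_0$ on more than half of $\ball$. If $(t,x)$ is not dilute, then for
each $v$ there is a subset of $\ball$, of measure at least $\frac38|\ball|$, on
which $F_*\ge2c_0$ and $|v-v_*|$ is at least half the radius of $\ball$. On this
subset $|v-v_*|^\gamma\gtrsim\ang v^{-3}$. Thus $\nu\gtrsim\ang v^2$, and such
points contribute $\lesssim Y_{j+1}$ to $Z_{j+1}$.

In case (iii) there are no dilute points. In case (ii), at a dilute point we have
$f\ge2c_0/\kappa\ge2$, and so $g_j\ge1$, on half of $\ball$. Then
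$\V[g_j^2]\gtrsim1$ by \eqref{det2}. The dilute points of $\Omega_{t_{j+1}}$
therefore have measure $\lesssim X_j^{4/3}$. Moreover $g_{j+1}\le\phi/\kappa$,
because $F\ge0$. In all cases we conclude that
\begin{equation}\label{Zest}
Z_{j+1}\lesssim Y_{j+1}+X_j^{4/3}.
\end{equation}

From \eqref{XYZ}, \eqref{Yest} and \eqref{Zest} we get
$X_{j+1}\le C\,16^jX_j^{1+\beta/2}$ whenever $X_j\le1$; this is trivial if $X_j=0$.
If $\eps_*$ is small, induction gives $X_j\le16^{-2j/\beta}X_0$. Letting
$j\to\infty$, we find that $(f-\ang v^{-q})_+$ vanishes for $\tau\le t\le T$.
\end{proof}

\section{Local and global existence}\label{sec:exist}

From now on we also assume \eqref{range}. Then $\gamma<1$, and $s<\frac12$ whenever
$\gamma\ge0$. We will translate the time variable without comment.

\subsection{Known results for bounded solutions}\label{sec:known}
We quote four facts.

\smallskip
\noindent{\bf (K1)} {\em Local theory.} Every admissible $F_0$ is the initial value
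of a regular solution on some interval. A regular solution on $[0,T_*)$, with
$T_*<\infty$, extends past $T_*$ provided that, as $t\uparrow T_*$, it stays bounded
in every $H^m_k$ and bounded away from zero on $\T^3\times B_1$.

For $\gamma<0$ this follows from the existence, smoothing and uniqueness theorems of
\cite{HST2}. For $\gamma\ge0$ the solution is started by \cite{AMUXYb}, and it is
smooth by \cite{AMUXYq}. The extension is obtained by restarting just before $T_*$
with a local existence and uniqueness theorem for polynomially decaying data. For
$\gamma=0$ this theorem is in \cite{MY}; see \cite[Corollary 1.3]{HST1}. For
$\gamma>0$ it is \cite[Theorem 1.3]{LLX}, together with the smoothing recorded in
the remarks which follow it.

\smallskip
\noindent{\bf (K2)} {\em Lower bounds} \cite[Theorem 1.2]{HST1}. Let $F$ be a regular
solution on $[0,T]$ with $\|F(t)\|_{L^\infty_6}\le C$, and let $F(0)\ge c>0$ on
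$\T^3\times\ball$. Then $F\ge c'e^{-|v|^2/c'}$ for $0<\tau\le t\le T$. The constant
$c'>0$ depends only on $C$, $c$, $\ball$, $\tau$ and an upper bound for $T$.

\smallskip
\noindent{\bf (K3)} {\em Regularity.} Let $F$ be a regular solution on $[0,T]$,
$T\le1$, with $F\ge c>0$ on $[0,T]\times\T^3\times\ball$ and
$\|F(t)\|_{L^\infty_q}\le C_q$ for all $q$. Then for $0<\tau\le t\le T$ the norm
$\|F(t)\|_{H^m_k}$ is bounded in terms of $m$, $k$, $\tau$, $c$, $\ball$ and $(C_q)$.
When $\gamma>0$, only $C_6$ is needed. This is \cite[Theorem 1.2]{IS} when
$\gamma+2s\ge0$. For $\gamma+2s<0$ it is the higher regularity estimate from the
proof of \cite[Theorem 1.1]{HST2}. Time derivatives are then bounded by means of the
equation.

\smallskip
\noindent{\bf (K4)} {\em Stability in Sobolev spaces.} There are $k_1$ and $\eps_1>0$
with the following property. Let $F$ be a regular solution, smooth up to $t=0$, with
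Schwartz data satisfying \eqref{conservation} and
$\|F(0)-\mu\|_{H^2_{k_1}}\le\eps_1$. If $\gamma\ge0$, then
$\|F(t)-\mu\|_{L^2}\lesssim e^{-2\lambda t}$ for some $\lambda>0$. If $\gamma\le0$,
then for all $k$ and $N$ there is a $k'$ such that
\[
\|F(t)-\mu\|_{L^2_k}\lesssim(1+t)^{-N}\|F(0)-\mu\|_{H^2_{k'}}.
\]
These are the decay estimates for the unique solution constructed in \cite{AMSY1} for
$\gamma>0$, and in \cite[Theorem 1.1]{CHJ} for $\gamma\le0$.

\smallskip
Unless stated otherwise, we apply Theorem \ref{PointEst} with $\phi=\mu$, $\ball=B_1$
and $4c_0=\inf_{B_1}\mu$.

\subsection{Local existence and continuation}

\begin{proof}[Proof of Theorem \ref{mainLOCAL}]
Let $F$ be a maximal regular solution on $[0,T_*)$ with admissible data. We claim that
\begin{equation}\label{continue}
T_*-t_1>T_0(F(t_1)),\qquad0\le t_1<T_* .
\end{equation}
If not, Theorem \ref{LpEst} bounds $F$ in every $L^p_k$ on $[t_1,T_*)$. Case (i) of
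Theorem \ref{PointEst}, with the plus sign and a large $\kappa=\kappa(q)$, then bounds
$F$ in every $L^\infty_q$ on $[t_1,T_*)$. Since $F_0$ is positive, (K2) gives a lower
bound up to $T_*$, and (K3) bounds every $H^m_k$ norm near $T_*$. By (K1) this
contradicts maximality. So \eqref{continue} holds, and it implies \eqref{rate}.

Now let $0\le F_0\in L^p_{k_0}$. With standard mollifiers $\chi_j$ in $(x,v)$, the
functions
\begin{equation}\label{approx}
F_0^j=(F_0\ind_{|v|\le j})*\chi_j+\mu/j
\end{equation}
are admissible and converge to $F_0$ in $L^p_{k_0}$. Let $T<T_0(F_0)$. For large $j$
the corresponding solutions $F^j$ exist on $[0,T]$, by \eqref{continue}, and satisfy
\eqref{double}. Along a subsequence, which may be taken independent of $T$, they
converge weak-$*$ in $L^\infty([0,T];L^p_{k_0})$ to some $F\ge0$ with the stated bound.

It remains to pass to the limit in the last term of \eqref{weak}. Since $k_0\ge8$ and
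$\gamma_-p'<3$, the function $\ang v^{-k_0}\ang{v_*}^{-k_0}\mathcal K\zeta$ has norm
$\lesssim|\zeta|_{C^2}$ in $L^{p'}(\R^6)$. Hence
\[
|\ang{\Q(F^j,F^j),\zeta}|\lesssim|F^j|^2_{L^p_{k_0}}|\zeta|_{C^2},
\]
and $\Tr F^j$ is bounded in $L^{3/2}_{t,x}W^{-4,3/2}_v$. Also $F^j$ is bounded in
$L^{3/2}_{t,x,v}$. Under these two bounds, the averaging lemma of DiPerna-Lions-Meyer
\cite{DLM} states that $\ang{F^j,\psi}$ is locally precompact in $L^{3/2}_{t,x}$ for
each $\psi\in C_c^\infty(\R^3)$. These averages are bounded in $L^3_{t,x}$, so they
converge to $\ang{F,\psi}$ in $L^2_{t,x}$. Finally,
$\ang v^{-k_0}\ang{v_*}^{-k_0}\mathcal K\zeta$ can be approximated in $L^{p'}(\R^6)$,
uniformly in $(t,x)$, by finite sums of products $\chi(t,x)\psi_1(v)\psi_2(v_*)$ with
$\chi$ bounded and $\psi_1,\psi_2\in C_c^\infty$. Each product passes to the limit, and
the error is small uniformly in $j$.
\end{proof}

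\subsection{Global existence and rapid decay}

\begin{proof}[Proof of Theorem \ref{mainGLOBAL}]
We first treat admissible data. Let $F$ be a maximal regular solution, with lifespan
$T_*$. Constants below depend on $\tau$ and $(A_k)$, but not on $\eta\le1$ or otherwise
on $F_0$. After decreasing $\tau$ we may assume that $\tau\le T_0(F_0)$ for all data
satisfying \eqref{data}. Then $T_*>\tau$ by \eqref{continue}, and Theorem \ref{LpEst}
bounds every $L^p_k$ norm on $[0,\tau]$.

{\em The entropy.} We have the elementary inequalities
\[
(\sqrt F-\sqrt\mu)^2\le F\log\frac F\mu-F+\mu\lesssim|F-\mu|\,(F+\ang v^2).
\]
By the $H$-theorem and the conservation laws, the integral of the middle expression does
not increase in time; the computation is justified by (K2). We apply the Cauchy-Schwarz
inequality on both sides, and recall that $p>3$, to obtain
\begin{equation}\label{L1}
\|F(t)-\mu\|_{L^1}\lesssim\eta^{1/4},\qquad0\le t<T_* .
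\end{equation}

{\em The initial layer.} If $\eta$ is small, then \eqref{L1} and case (ii) of Theorem
\ref{PointEst}, with $q=6$ and $\kappa=c_0$, give $F\ge3c_0$ on
$[\tau/4,\tau]\times\T^3\times B_1$. Case (iii), with the plus sign and a large
$\kappa=\kappa(q)$, now bounds every $L^\infty_q$ norm on $[\tau/2,\tau]$. This needs no
further smallness of $\eta$. By (K3),
\begin{equation}\label{smooth}
\|F(t)\|_{H^m_k}\le C_{m,k}\qquad\text{for all }m,k,
\end{equation}
when $3\tau/4\le t\le\tau$. We interpolate between \eqref{L1} and \eqref{smooth}, and
decrease $\eta$. Then $\|F(t)-\mu\|_{L^\infty_6}\le c_0$ on $[3\tau/4,\tau]$, and (K4)
applies from time $\tau$.

{\em The continuity argument.} Let $t_*$ be the supremum of those $t\in[\tau,T_*)$ for
which $\|F-\mu\|_{L^\infty_6}\le2c_0$ on $[3\tau/4,t]$. On $[3\tau/4,t_*)$ we have
$F\ge2c_0$ for $v\in B_1$. We claim that \eqref{smooth} holds for $\tau\le t<t_*$, with
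constants independent of $t_*$ and $\eta$. If $\gamma>0$, this is (K3) on
$[t-\tau/4,t]$. If $\gamma\le0$, then (K4) bounds every $L^2_k$ norm uniformly in time.
Since $F$ is bounded, the same is true of every $L^p_k$ norm. We then apply case (iii) of
Theorem \ref{PointEst} on $[t-\tau/4,t]$, followed by (K3) on $[t-\tau/8,t]$. This proves
the claim.

Interpolating with \eqref{L1} and decreasing $\eta$ for the last time, we get
$\|F-\mu\|_{L^\infty_6}\le c_0$ on $[\tau,t_*)$. Thus $t_*=T_*$, and then $T_*=\infty$ by
\eqref{rate}. The decay \eqref{decay} follows from (K4), \eqref{smooth} and the
inequality $\|u\|_{H^m_k}^2\lesssim\|u\|_{L^2}\|u\|_{H^{2m}_{2k}}$.

{\em Rough data.} For general $F_0$ we use the approximations \eqref{approx}. To restore
\eqref{conservation}, replace them by $a_jF_0^j(x,b_jv+u_j)$ for suitable
$(a_j,b_j,u_j)\to(1,1,0)$. The new data are admissible and converge to $F_0$ in every
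$L^p_k$. For large $j$ they satisfy \eqref{data} with $C_k(1+A_k)$ and $2\eta$ in place
of $A_k$ and $\eta$. If $\eta$ is small, the solutions $F^j$ are therefore global, and the
bounds above are uniform in $j$. As in the proof of Theorem \ref{mainLOCAL}, a subsequence
converges to a weak solution. The limit inherits the $L^p_k$ bounds, and it inherits
\eqref{smooth} and \eqref{decay} for $t\ge\tau$.

{\em Instantaneous smoothing.} Suppose finally that $F_0$ is bounded below on the product
of $\T^3$ with a ball. Then there is a $0\le\phi\in C_c^\infty(\R^3)$, with
$\phi\ge4c_0>0$ on a smaller ball $\ball$, such that $F_0^j\ge\phi$ for large $j$. We use
Theorem \ref{PointEst} with these new $\phi$, $c_0$ and $\ball$. Case (i), with the minus
sign and $\kappa=c_0$, gives $F^j\ge3c_0$ on $[0,T_1]\times\T^3\times\ball$ for a small
$T_1\in(0,\tau)$ independent of $j$. For any $t_1\in(0,T_1)$, case (iii) with a large
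$\kappa$ bounds every $L^\infty_q$ norm on $[t_1,T_1]$. Case (i), with the plus sign,
extends these bounds to $[T_1,\tau]$. By (K2) and (K3), all derivatives of $F^j$ are
bounded on compact subintervals of $(t_1,\tau]$, uniformly in $j$. Since $t_1$ is
arbitrary, the limit is smooth for all $t>0$.
\end{proof}

\appendix
\section{Carleman's representation and a pointwise bound}\label{app}

We prove \eqref{pointQ} by the argument of \cite[Lemma 2.3]{IMS}. Write
\[
\Q(F,\psi)=\int dv_*d\sigma~BF_*'(\psi'-\psi)+\psi\int dv_*d\sigma~B(F_*'-F_*).
\]
By \eqref{cancel}, with the roles of $v$ and $v_*$ exchanged, the second term is
$C_B\psi\int dv_*|v-v_*|^\gamma F_*$. In the first term put $v'=v+u$ and $v_*'=v+z$.
Carleman's representation \cite[Proposition A.2]{GS} turns it into
$\int du\,K(u)(\psi(v+u)-\psi(v))$, where
\[
K(u)=\frac4{|u|}\int_{z\perp u}d\pi_z~F(v+z)\,(|u|^2+|z|^2)^{\frac{\gamma-1}2}\,
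b\Big(\frac{|z|^2-|u|^2}{|z|^2+|u|^2}\Big)
\]
and $d\pi_z$ is Lebesgue measure on the plane. On the support of $b$ we have $|z|\ge|u|$,
and $\theta$ is comparable to $|u|/|z|$. Hence
\[
K(u)\lesssim|u|^{-3-2s}\int_{z\perp u}d\pi_z~F(v+z)|z|^{\gamma+2s+1}.
\]
Since $K$ is even, we may replace $\psi(v+u)-\psi(v)$ by its even part in $u$, which is
$\lesssim|\psi|_{C^2}\min\{1,|u|^2\}$. Now \eqref{pointQ} follows from polar coordinates in
$u$ and the identity
\[
\int_{\sph}d\omega\int_{z\perp\omega}d\pi_z~|z|\,\Phi(z)=2\pi\int_{\R^3}dz~\Phi(z).
\]

\end{document}
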